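# Soulé's theorem for schemes with complex multiplication

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

In this paper we prove Jannsen's vanishing conjecture for the Hecke characters of an arbitrary CM field, at every odd prime. We then use it to express orders of vanishing of zeta-functions of regular schemes in terms of $p$-adic cohomology.

Let $X$ be a regular scheme of dimension $d$, projective and flat over Spec $\mathbb Z$, with generic fiber $X_0$. Write $V^j=H^j(X_{0,\bar{\mathbb Q}},\mathbb Q_p)$. Lichtenbaum [Li] has proposed a formula for the leading term of $\zeta(X,s)$ at an integer $r$. It presupposes that étale motivic cohomology is finitely generated and that Beilinson's regulators are isomorphisms. For $r>d$ these assumptions prescribe the dimensions of the groups $H^j(X[1/p],\mathbb Q_p(r))$, and the prescription amounts to
$$H^2(G_{\mathbb Q,\Sigma},V^j(r))=0,$$
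where $\Sigma$ is a finite set containing $p$ and the bad primes. Jannsen [Ja] conjectured this vanishing for all $r\ge j+2$. For number rings it is a theorem of Soulé [So]. His proof uses the results of Quillen and Borel on $K$-groups, whose analogues in higher dimension are not known.

Throughout, $p$ is odd, and the cyclotomic character $\epsilon$ has Hodge–Tate weight $-1$.

**Theorem 0.1.** *Let $K$ be a CM field and $\chi:G_{K,\Sigma}\to\bar{\mathbb Q}_p^\times$ a de Rham character, where $\Sigma$ is finite and contains the places above $p$. If all Hodge–Tate weights of $\chi$ are at most $-2$, then*
$$H^2(G_{K,\Sigma},\chi)=0,\qquad \dim H^1(G_{K,\Sigma},\chi)=\tfrac12[K:\mathbb Q].$$

Vanishing at one cyclotomic twist forces the second Iwasawa cohomology group to be torsion. So we obtain:

**Corollary 0.2.** *The weak Leopoldt conjecture over the cyclotomic $\mathbb Z_p$-extension holds for every algebraic Hecke character of a CM field.*

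We say that $X_0$ has *CM cohomology* if, over some CM field, every $V^j\otimes\bar{\mathbb Q}_p$ becomes a successive extension of characters. Examples are the Fermat hypersurfaces of any degree and dimension, CM abelian varieties defined together with their endomorphisms over a CM field, and products of these.

**Theorem 0.3.** *Let $X_0$ be smooth and projective of dimension $d-1$ over $\mathbb Q$, with CM cohomology.*

*a) Jannsen's conjecture holds for $X_0$: $H^2(G_{\mathbb Q,\Sigma},V^j(r))=0$ for $r\ge j+2$.*

*b) Let $X$ be a regular projective flat model and $r>d$. Then for all $j$*
$$\dim H^{j+1}(X[1/p],\mathbb Q_p(r))=\dim H^{j+1}_{\mathcal D}(X_{/\mathbb R},\mathbb R(r)),$$
*and*
$$\operatorname{ord}_{s=d-r}\zeta(X,s)=\sum_j(-1)^j\dim H^{j+1}(X[1/p],\mathbb Q_p(r)).$$

*c) If moreover the groups $H^j_{et}(X,\mathbb Z(r))$ are finitely generated for $j\le 2r+1$, then the source and target of each Beilinson regulator in weight $r$ have the same dimension.*

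As far as we know, the earlier results for characters other than Artin–Tate characters either need regularity hypotheses on $p$ or leave out a finite set of unspecified twists. Results of the second kind come from the Euler systems of Rubin [Rub], for imaginary quadratic fields, and of Kato [Kat], for modular forms. The vanishing of $H^2$ is, for example, a hypothesis in Kings's theorem [Ki] on the Tamagawa number conjecture for CM elliptic curves.

We do not prove finite generation, nor the leading term formula itself. The prime $2$ and the boundary weight $r=d$ are also not covered.

Our proof uses neither Euler systems nor any new result on $K$-theory. A non-zero class in $H^2$ is dual to an extension of characters in which the weights go the wrong way. We deform it to a family of irreducible conjugate self-dual representations, and show that a tensor product of such families lies in a Hida family on a definite unitary group. The reducible point is then classical, and its weights contradict the description of the discrete spectrum.

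Several ideas are borrowed. The dimension count at a reducible point is modeled on Skinner and Wiles [SW]; see also Dotto and Thorne [DT]. The use of congruences modulo high powers of $p$ goes back to Khare and to Thorne, as explained in [DT]. Potential automorphy by means of the Dwork family is due to Harris, Shepherd-Barron and Taylor [HST]. Patching of pseudo-representations with bounded errors comes from Pan [Pa] and Newton–Thorne [NT]. Section 1 is in the spirit of Mazur and Rubin [MR].

The sections are as follows.

Section 1: Selmer groups and base change.

Section 2: Ordinary automorphic forms.

Section 3: A family of three-dimensional representations.

Section 4: Proof of Theorem 0.1.

Section 5: Approximation by the Dwork family.

Section 6: The lifting theorem.

Section 7: The case of regular schemes.

## §1. Selmer groups and base change.

Let $E$ be a sufficiently large finite extension of $\mathbb Q_p$, with ring of integers $O$. For a (totally imaginary) CM field $K$, let $K^+$ be its maximal real subfield, $g=[K^+:\mathbb Q]$, and $c$ a complex conjugation. In any number field $F$, let $S$ be the set of places above $p$. For finite $\Sigma\supset S$ put
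$$C_c(\Sigma,M)=\operatorname{Cone}\Big(C(G_{F,\Sigma},M)\to\bigoplus_{v\in S}C(G_v,M)\Big)[-1],$$
with cohomology $H^i_c(\Sigma,M)$. No condition is imposed outside $S$.

Call $K$ *admissible* if $K^+\neq\mathbb Q$, the extension $K/K^+$ is unramified at all finite places, and the places in $S$ split in it. This property passes to CM extensions. It can be achieved by adjoining an imaginary quadratic field in which $p$ splits, and then a totally real field with suitable completions. In the same way we can remove any finite ramification of a Galois representation.

Let $\chi$ be as in Theorem 0.1, and put $\psi=\chi^{-1}\epsilon$. All Hodge–Tate weights of $\psi$ are positive. It is pure of some weight $w\ge2$, and $\psi\psi^c\epsilon^w$ has finite order. By weights, $H^0(K_v,\psi)=0$ for all finite $v$, and $H^1(K_v,\psi)=0$ for $v\nmid p$.

Let $D(K)\subset H^1(K,\psi)$ be the space of everywhere locally trivial classes. By Poitou–Tate duality it is dual to $H^2(G_{K,\Sigma},\chi)$. It injects into $D(K')$ for $K'/K$ finite. By Tate's Euler characteristic formula, Theorem 0.1 is equivalent to $D(K)=0$.

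Soulé's theorem says that $H^2(G_{F,\Sigma},\mathbb Q_p(j))=0$ for all number fields $F$ and all $j\ge2$. This settles the case where $\psi/\psi^c$ has finite order, which includes the case $w=2$. **Until the end of §4 we suppose that $D(K)\ne0$.** Then $\psi/\psi^c$ has infinite order and $w\ge3$.

**Proposition 1.1.** *After replacing $K$ by a CM extension, we may assume:*

*a) $K$ is admissible, and $\psi=\varphi^3$ for a character $\varphi$ unramified outside $p$;*

*b) $0<\dim D(K)\le g/4$.*

*Proof.* The obstruction to a cube root lies in $H^2(K,\mathbb Z/3)$, and dies in the cyclotomic $\mathbb Z_3$-extension. So we may assume a), which is preserved by CM extensions.

Put $D=D(K)$, $h=\dim D$ and $D'=H^1(G_{K,S},\chi)$, so that $\dim D'=h+g$. Choose $b$ with $h\le2b\le h+1$. Let $\mathcal N\subset G_{K,S}$ be the subgroup acting trivially on $\psi$, on $\psi^c$, and on all $p$-power roots of units of $K^+$. The quotient by $\mathcal N$ is an extension of an abelian group by a subgroup of some $\mathbb Z_p(1)^a$. Since $\psi,\chi\notin\{1,\epsilon\}$, restriction to $\mathcal N$ is injective on $D$ and on $D'$.

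Evaluation at $\tau$ and $c\tau c$ gives a homomorphism
$$\mathcal N\to D^\vee\oplus D^\vee\oplus D'^\vee\oplus D'^\vee.$$
It is equivariant for the four distinct characters $\psi,\psi^c,\chi,\chi^c$. So its image spans, and is therefore Zariski dense. Hence there are $\tau_1,\dots,\tau_b\in\mathcal N$ such that evaluation at the $2b$ elements $\tau_i,\ c\tau_ic$ is injective on $D$ and maps $D'$ onto $E^{2b}$.

For each $\nu$ choose places $q_1,\dots,q_b$ of $K^+$ which split in $K$ and in the field of $p^\nu$-th roots of units of $K^+$, and whose Frobenius elements tend to the $\tau_i$ as $\nu\to\infty$. Let $Q_\nu$ be the set of $2b$ places of $K$ above them. By class field theory there is a surjection $\omega_\nu:G_{K^+}\to\mathbb Z/p^{\nu'}$, with $\nu'\ge\nu$, ramified only at the $q_i$, where inertia has image of bounded index. Here and below, bounded means independently of $\nu$ and of the integer $k$ to come.

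Twist $O(\psi)$ by the character $(1+T)^{\omega_\nu}$, with values in $O[[T]]/((1+T)^{p^{\nu'}}-1)$. The resulting complex $C_c(S\cup Q_\nu,\cdot)$ over $K$ is perfect. Its minimal model has bounded ranks and begins in degree $1$. Let $d_\nu$ be the matrix of the first differential, lifted to $O[[T]]$. Passing to a subsequence, we may assume $d_\nu\to d_\infty$.

We claim that $d_\infty$ is injective. If not, it kills a vector with non-zero constant term. For any $k$ and large $\nu$, this gives a class $\xi\in H^1_c(S\cup Q_\nu,O(\psi)/p^k)$, whose order is $p^k$ up to a bounded factor, and which lifts modulo $T^2$. Thus $\omega_\nu\cup\xi=0$.

Pair $\xi$ with integral classes in $D'$ and apply the reciprocity law. Since $D'\to E^{2b}$ is onto, a bounded multiple $\xi'$ of $\xi$ is unramified at $Q_\nu$. At $q\in Q_\nu$, the invariant of $\omega_\nu\cup\xi'$ is $\xi'(\mathrm{Frob}_q)$ times the value of $\omega_\nu$ on a tame generator. So a bounded multiple of $\xi'$ vanishes on all these Frobenius elements. Since $D\to E^{2b}$ is injective, $\xi$ has bounded order. This is a contradiction for large $k$.

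Some maximal minor of $d_\infty$ is therefore non-zero. It does not vanish at $\zeta-1$ when $\zeta$ has order $p^j$ with $j>j_0$, say. Fix a large $j$, and then take $\nu$ so large that the same minor of $d_\nu$ is non-zero at $\zeta-1$ for all $\zeta$ of order between $p^{j_0+1}$ and $p^j$. Let $K'/K$ be the CM extension of degree $p^j$ cut out by $\omega_\nu$. By Shapiro's lemma, $\dim D(K')$ is at most $p^{j_0}$ times the number of columns of $d_\infty$. This bound is independent of $j$, which proves b). ∎

## §2. Ordinary automorphic forms.

Let $K$ be admissible and $n$ odd. Put $\mathcal G_n=GL_n\rtimes\{1,\theta\}$, where $\theta(x)=J\,{}^tx^{-1}J$ and $J$ is antidiagonal with entries $1$. A *polarized representation* is a continuous homomorphism $\rho:G_{K^+,S}\to\mathcal G_n(\bar{\mathbb Q}_p)$ with $\rho^{-1}(GL_n)=G_{K,S}$. Equivalently, it is a representation of $G_{K,S}$ with a non-degenerate symmetric form satisfying $\langle\gamma a,c\gamma c\,b\rangle=\langle a,b\rangle$. Each complex conjugation fixes a subspace of $\mathfrak{gl}_n$ of dimension $n(n-1)/2$.

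For $v\in S$ fix a decomposition group $G_v\subset G_K$. An *ordinary datum* is a polarized representation together with a $G_v$-stable full flag for each $v$. We write $\chi_{v,1},\dots,\chi_{v,n}$ for the characters on the graded pieces, starting with the line. The datum is *dominant* if these are de Rham and, at every embedding, their weights increase strictly. Ordinary data can be restricted to CM extensions. They can be tensored, using lexicographic flags in which the first factor varies fastest.

We recall what we need of Hida theory for the definite unitary group in $n$ variables over $K^+$. We twist Galois representations by $\epsilon^{(n-1)/2}$, so that they are polarized in the above sense.

Let $Q$ be a set of $s$ split places outside $S$ whose norms are $1$ modulo $p^\nu$. We use hyperspecial level outside $S\cup Q$. Let $M_{Q,0}$ be the Pontryagin dual of the ordinary forms with coefficients $E/O$, with infinite level at $p$ and Iwahori level at $Q$. Let $M_Q$ be the same for the kernel of the diagonal map from the Iwahori subgroup to $\Delta=(\mathbb Z/p^\nu)^{ns}$. Let $\Lambda$ be the Iwasawa algebra of a small open subgroup of the diagonal torus at $p$; it is a power series ring in $ng$ variables. Write $M=M_\emptyset$, with Hecke algebra $\mathbb T$.

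**(A)** $M_Q$ is finite free over $\Lambda[\Delta]$, and its $\Delta$-coinvariants are $M_{Q,0}$.

**(B)** The Hecke algebra of $M_Q$, including the torus operators at $S\cup Q$, is generated by the values of a conjugate self-dual determinant [Ch] of $G_{K,S\cup Q}$ and of characters $\chi_{v,i}$ of $G_v$, for $v\in S\cup Q$. The determinant restricted to $G_v$ is that of $\bigoplus_i\chi_{v,i}$. The ring $\Lambda[\Delta]$ acts through these characters on inertia. For $v\in S$, $\gamma\in G_K$ and $\gamma_i\in G_v$,
$$\operatorname{tr}\Big(\gamma\prod_{i=1}^n(\gamma_i-\chi_{v,i}(\gamma_i))\Big)=0.\tag{2.1}$$

**(C)** A $\bar{\mathbb Q}_p$-point of $\mathbb T$ with dominant characters is classical. Its Galois representation is then $\bigoplus_i \sigma_i\otimes(1\oplus\epsilon^{-1}\oplus\dots\oplus\epsilon^{1-d_i})$, with $\sigma_i$ pure of weight $1-d_i$.

**(D)** An ordinary, regular algebraic, conjugate self-dual cuspidal representation of $GL_n(\mathbb A_K)$ which is unramified outside $p$ gives a point of $\mathbb T$, with dominant characters.

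For Hida theory see [Ge, §2], and for the places in $Q$ see [NT, §§3–4]. The last sentence of (C), and (D), use base change and descent [La], the classification of the discrete spectrum [MW], and purity [Ca].

We call an ordinary datum *pro-automorphic* if its determinant and characters come from a point of $\mathbb T$.

**Lemma 2.1.** *Let $\rho$ be a representation of $G_K$ over a finite local $E$-algebra whose reduction is absolutely irreducible. Suppose that its determinant on $G_v$ is that of $\bigoplus\chi_{v,i}$, that these characters have distinct reductions, and that (2.1) holds. Then $\rho$ has a $G_v$-stable flag with characters $\chi_{v,i}$.*

*Proof.* By irreducibility the product in (2.1) acts as zero, and by linearity this remains so for $\gamma_i$ in the group algebra. The image of that algebra contains orthogonal idempotents $e_i$ of rank one with $\chi_{v,j}(e_i)=\delta_{ij}$. Taking $\gamma_j=1-e_j$ for $j\neq i$ gives $e_{\ge i}(\rho(\gamma_i)-\chi_{v,i}(\gamma_i))e_{\le i}=0$, which is the assertion. ∎

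The next theorem will be proved in §§5 and 6.

**Theorem 2.2.** *Let $n\ge9$ be odd, and let $W$ be the ring of integers of an unramified extension of $\mathbb Q_p$. Let $\rho$ be an ordinary datum with values in $SL_n(W)\rtimes\{1,\theta\}$. Suppose that, for every finite $K'/K$, the elements of $\rho(G_{K'(\mu_{p^\infty})})$ with distinct eigenvalues span $M_n(\bar{\mathbb Q}_p)$. Then there are an integer $m$ and a CM extension $K'/K$ such that every ordinary datum congruent to $\rho$ modulo $p^m\bar{\mathbb Z}_p$ is pro-automorphic over $K'$.*

The congruence concerns only the homomorphisms, not the flags.

## §3. A family of three-dimensional representations.

Let $K$ be as in Proposition 1.1. Let $B=TU$ be the upper triangular subgroup of $SL_3$, let $B^-$ be the opposite Borel subgroup, and put $\mathfrak g=\mathfrak{sl}_3$. Put
$$\chi_1=\varphi^2\varphi^c,\qquad\chi_2=\varphi^{-1}\varphi^c,\qquad\chi_3=(\chi_1^c)^{-1}.$$
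Then $\chi_1/\chi_2=\psi$ and $\chi_2/\chi_3=\psi^c$. The representation $\operatorname{diag}(\chi_1,\chi_2,\chi_3)$ extends to $x:G_{K^+,S}\to T\rtimes\{1,\theta\}$, with $x(c)=\theta$.

**Proposition 3.1.** *There is a lift $\rho_0:G_{K^+,S}\to B(E)\rtimes\{1,\theta\}$ of $x$ whose two adjacent extensions are non-split over $K$, and there are $u_v\in U(E)$ with $u_v^{-1}\rho_0u_v=x$ on $G_v$ for all $v\in S$.*

*Proof.* Through $x$, the Galois group acts on the center $U_0$ of $U$ by a character $\eta$ extending $\psi\psi^c$, and on $U/U_0$ by $\operatorname{Ind}\psi$. An involution in $T\theta$ acts on $U_0$ by $-1$, so $\eta^{-1}\epsilon$ is totally even. It is $\epsilon^{w+1}$ times a finite character. By Soulé's theorem and the Euler characteristic formula, all its $G_{K^+,S}$-cohomology vanishes. By duality, $H^i_c(S,\eta)=0$ for all $i$.

Regard a non-zero element of $D(K)$ as a class in $H^1(G_{K^+,S},U/U_0)$. The obstruction to lifting it to $U$ is locally trivial, hence zero. At each $v\in S$ a lift comes from $H^1(G_v,\eta)$. We can make it trivial at all $v\in S$ by a global class in $H^1(G_{K^+,S},\eta)$. ∎

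Conjugating by $\operatorname{diag}(p^a,1,p^{-a})$, we may assume $\rho_0\equiv x$ and $u_v\equiv1$ modulo $p$. Let $R$ be the complete Noetherian local $O$-algebra classifying lifts $y:G_{K^+,S}\to SL_3\rtimes\{1,\theta\}$ of the reduction of $x$, with lifts $u_v\in U$ of $1$ such that $u_v^{-1}y(G_v)u_v\subset B^-$. Its $\bar{\mathbb Q}_p$-points are ordinary data. At $\rho_0$ the local characters are $\chi_3,\chi_2,\chi_1$, in this order.

By Jordan's theorem there is an integer $a$ such that $[\gamma^a,\gamma'^a]=1$ holds in every irreducible subgroup of $SL_3$ whose Zariski closure has a torus as identity component. Call $y$ *good* if $y(G_K)$ is absolutely irreducible and does not satisfy this identity. This is a Zariski open condition on the traces of $y$. For good $y$, Clifford's theorem shows that the identity component of the Zariski closure is $SO_3$ or $SL_3$.

**Proposition 3.2.** *Every irreducible component $Z$ of Spec $R[1/p]$ through $\rho_0$ has dimension at least $2g+8$, and its good points are dense.*

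*Proof.* The completed local ring at $\rho_0$ classifies deformations of $(\rho_0,(u_v))$ to finite local $E$-algebras. Put $\mathfrak b_v^-=\operatorname{Ad}(u_v)\mathfrak b^-$. The tangent vectors are the $1$-cocycles of
$$\operatorname{Cone}\Big(C(G_{K^+,S},\mathfrak g)\to\bigoplus_{v\in S}C(G_v,\mathfrak g/\mathfrak b_v^-)\Big)[-1],$$
and obstructions lie in its $H^2$. Its $H^3$ vanishes, because $H^0(G_{K^+,S},\mathfrak g(1))=0$. The Euler characteristic formulas give $h^1-h^0-h^2=5g-3g$. This proves the bound.

Suppose that the representation is absolutely reducible at the generic point of $Z$. By self-duality it has a stable line there. Let $\mathcal O$ be the ring of an irreducible component of the completion of $Z$ at $\rho_0$. The scheme of $G_K$-stable lines is projective and dominant over $\mathcal O$. Its special fiber is a single reduced point, since $\rho_0$ is uniserial with distinct characters. So it equals Spec $\mathcal O$. The resulting line is isotropic, since $\chi_1\chi_1^c\neq1$. Thus the representation over $\mathcal O$ is conjugate into $B\rtimes\{1,\theta\}$.

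Deformations of this kind are governed by the same cone, with $\mathfrak b$ in place of the first $\mathfrak g$. Since $\mathfrak u\to\mathfrak g/\mathfrak b_v^-$ is an isomorphism,
$$\dim\mathcal O\le8+\dim H^1_c(S,\mathfrak u)+\dim H^1(G_{K^+,S},\mathfrak t)\le8+\dim D(K)+g+1+\delta,$$
where $\delta$ is the Leopoldt defect of $K$. By Waldschmidt [Wal], $\delta$ is at most half the unit rank, so $\delta\le(g-1)/2$. As $\dim D(K)\le g/4$ and $g\ge4$, we get $\dim\mathcal O<2g+8$, a contradiction.

Finally, the identity $[\gamma^a,\gamma'^a]=1$ fails at $\rho_0$. Indeed, the affine action defined by the first extension contains a non-trivial translation and a dilation of infinite order. ∎

Enlarging $E$, fix a geometrically irreducible such $Z$, with its reduced structure. By normalizing a curve through $\rho_0$, we may also assume that $\rho_0$ is a limit of good regular $E$-points of $Z$.

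There is $\gamma_0\in G_K$ for which the function
$$\kappa(y)=\operatorname{tr}y(\gamma_0)\operatorname{tr}y(\gamma_0^{-1})$$
is not constant on $Z$. Otherwise $\operatorname{End}(y)$ would always have the same semisimplification as $\operatorname{End}(\rho_0)$, which is a sum of characters.

**Lemma 3.3.** *Let $y_1,\dots,y_e$ be good, with the $\kappa(y_i)$ distinct. Then $\bigotimes y_i$ satisfies the spanning hypothesis of Theorem 2.2. In particular it is irreducible on every open subgroup.*

*Proof.* Let $\mathfrak h_i$ be the Lie algebra of the Zariski closure of $y_i(G_K)$. The Lie algebra of the closure of the joint image maps onto each simple algebra $\mathfrak h_i$. If it is not their product, Goursat's lemma gives a $G_K$-isomorphism $\mathfrak h_i\cong\mathfrak h_j$ with $i\ne j$. But $\operatorname{End}(y_i)$ is $\mathfrak h_i\oplus1$ for $SL_3$ and $\mathfrak h_i\otimes\mathfrak h_i$ for $SO_3$, so then $\kappa(y_i)=\kappa(y_j)$.

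Taking commutators, we see that the closure of the image of $G_{K'(\mu_{p^\infty})}$ also has Lie algebra $\prod\mathfrak h_i$. This acts irreducibly on the tensor product, with weights of multiplicity one. The lemma follows by Zariski density. ∎

We have no control over the ramification of $E$. The next proposition gets around this.

**Proposition 3.4.** *Let $E'$ be the unramified quadratic extension of $E$, and $\sigma_1,\dots,\sigma_e$ its embeddings into $\bar{\mathbb Q}_p$. There is $y\in Z(E')$ such that a conjugate of $\bigotimes y^{\sigma_i}$ satisfies the hypotheses of Theorem 2.2, with $n=3^e$.*

*Proof.* Near a good regular $E$-point, $\kappa$ is a non-constant analytic function on the manifold $Z(E')$. So there are good $y\in Z(E')$, arbitrarily close to $\rho_0$, for which $\kappa(y)$ generates $E'$ over $\mathbb Q_p$. Lemma 3.3 applies to their conjugates.

By Galois descent, $\bigotimes y^{\sigma_i}$ and its form are defined on a $\mathbb Q_p$-vector space independent of $y$. It remains to find a stable self-dual lattice over some $W$. Such a lattice for $\rho_0$ also serves for all nearby $y$, so we may treat $\rho_0$.

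Take $W$ containing $\sqrt{-1}$ and with residue field containing that of $E'$. Over $W[1/p]$ we have $\bigotimes\rho_0^{\sigma_i}=Y\otimes Y$, where $Y$ is the corresponding product over the embeddings of $E$. Let $L\subset Y$ be maximal among stable lattices with $L\subset L^\vee$. Then $pL^\vee\subset L$. The lattice $L_1=L\otimes L+p(L^\vee\otimes L^\vee)$ is contained in its dual, and
$$L_1^\vee/L_1=\big(L/pL^\vee\otimes L^\vee/L\big)\perp\big(L^\vee/L\otimes L/pL^\vee\big).$$
The graph of $\sqrt{-1}$ times the interchange of factors is a stable Lagrangian subspace. Its inverse image is a stable self-dual lattice. After enlarging $W$, this lattice has a basis with Gram matrix $J$. The determinant of the representation is trivial, and $e\ge2$. ∎

## §4. Proof of Theorem 0.1.

Let $R_Z$ be the quotient of $R$ by the prime ideal of $Z$. Let $A\subset R_Z$ be the closed subalgebra generated by the coefficients of the characteristic polynomials and the values of the local characters. It is a complete Noetherian local domain [Ch]. A good point with distinct local characters is determined up to conjugacy by its restriction to $A$. So Proposition 3.2 gives $\dim A[1/p]\ge2g$.

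Apply Theorem 2.2 to the representation of Proposition 3.4, and let $K'$ be the resulting field.

**Lemma 4.1.** *For all points $a_i:A\to\bar{\mathbb Q}_p$ extending $\sigma_i|_O$, the product $a_1\otimes\dots\otimes a_e$ is pro-automorphic over $K'$.*

*Proof.* The relevant local factor of $\mathbb T$ is a quotient of the universal ring for determinants with local characters. So pro-automorphy is the vanishing of certain elements of the completed tensor product of $e$ copies of $A$. They vanish when each $a_i$ comes from a point of $Z$ in a small neighborhood of $y^{\sigma_i}$. Such a neighborhood is Zariski dense, as $Z$ is geometrically irreducible. We conclude by varying one $a_i$ at a time. ∎

The local characters, restricted to small open subgroups of the local units, make $A$ an algebra over an Iwasawa algebra $\Lambda_0$ in $2g$ variables.

**Lemma 4.2.** *The map Spec $A\to$ Spec $\Lambda_0$ is finite and surjective.*

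*Proof.* Fix $a_2,\dots,a_e$, with values in a finite extension $O'$ of $O$. Lemma 4.1 gives a homomorphism $\mathbb T\to A\otimes_OO'$. Let $\bar A$ be a quotient domain of the target in which the maximal ideal of $\Lambda_0$ vanishes. Since $\mathbb T$ is finite over the Iwasawa algebra of any open subgroup of the torus, its image in $\bar A$ is finite.

It follows that the eigenvalues over $\bar A$ of elements of $G_{K'}$, and hence of $G_K$, are algebraic over $\mathbb F_p$. These include the values of the local characters. So $\bar A$ is a finite field, and $A$ is finite over $\Lambda_0$. Surjectivity follows from the dimension bound. ∎

We now take $a_1=\rho_0$, with $\sigma_1$ the given embedding, and choose $a_2,\dots,a_e$ successively so that:

(i) $a_2,\dots,a_e$ are good, with distinct values of $\kappa$;

(ii) the local characters of $\chi_2\otimes a_2$, and those of $a_i$ for $i>2$, are de Rham;

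(iii) at every embedding, the successive weights of $a_i$ increase by more than the total range of the weights of $a_1\otimes\dots\otimes a_{i-1}$.

At each step, (ii) and (iii) hold above a Zariski dense set of points of Spec $\Lambda_0$. Here we use that the weights of $\chi_2$ lie in $\frac13\mathbb Z$. Condition (i) excludes a proper closed subset of Spec $A$. So the choice is possible by Lemma 4.2.

Put $Y=\chi_2\otimes a_2\otimes\dots\otimes a_e$. It is irreducible over $K'$ by Lemma 3.3. The semisimplification of $\bigotimes a_i$ is
$$(\psi^c)^{-1}Y\ \oplus\ Y\ \oplus\ \psi Y.$$
Since all weights of $\psi$ and $\psi^c$ are positive, the characters of $\bigotimes a_i$ are dominant. By Lemma 4.1, (C) applies to it.

So $Y$ is pure, of weight $u$ say. Moreover the set $\{u-w,u,u+w\}$ is symmetric about $0$, and contains $v-2$ whenever it contains some $v>0$. Thus $u=0$ and $w-2\in\{0,-w\}$. This contradicts $w\ge3$. Hence $D(K)=0$, and Theorem 0.1 follows from Theorem 2.2. ∎

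## §5. Approximation by the Dwork family.

Let $\rho$ be as in Theorem 2.2. We will approximate it by an automorphic representation *unramified outside $p$*. For this we use a Dwork family of even degree, whose monodromy at the finite singular points has finite order.

Choose $N=2\ell_1\ell_2$, with distinct primes $\ell_i>\max(n,p)$, such that the order of $p$ is odd modulo $\ell_1$ and is divisible by $[W:\mathbb Z_p]$ modulo $\ell_2$. This is possible by Zsigmondy's theorem. Enlarge $W$ to $\mathbb Z_p[\zeta_N]$, and $K$ to $K(\zeta_N)$.

Choose a set $\mathcal B$ of $n$ non-zero residues modulo $N$, with sum $N/2$, consisting of $1$ and even residues. Let $\mathbf a\in(\mathbb Z/N)^N$ contain $0$ exactly $n+1$ times, and each non-zero residue outside $\mathcal B$ once. Its entries sum to zero. Over $\mathcal T=\mathbb A^1-\mu_N$ consider the hypersurfaces
$$X_1^N+\dots+X_N^N=NtX_1\cdots X_N.$$
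The group $\{\xi\in\mu_N^N:\prod\xi_i=1\}$ acts on them. Let $\mathcal V$ be the $\mathbf a$-eigenspace of the primitive middle cohomology. We use the following facts from [Kz, §§3, 5].

The rank of $\mathcal V$ is the number of $j$ for which no entry of $\mathbf a+j$ is zero, that is, $n$. The Hodge degrees are the numbers $\sum_i\{(a_i+j)/N\}-1$ for these $j$. They are $n$ consecutive integers, and the same holds for every conjugate of $\mathbf a$. Geometrically, $\mathcal V$ is the pull-back by $t\mapsto t^N$ of a hypergeometric local system. The local monodromy of the latter has eigenvalues $\zeta_N^b$, $b\in\mathcal B$, at $0$ (for a suitable choice of $\zeta_N$), is a reflection at $1$, and is regular unipotent at $\infty$.

We show in the appendix that the geometric monodromy of the $p$-adic realization contains $SL_n(W)$.

The group $G_K$ acts on the graded pieces of the monodromy filtration at $\infty$ by characters $\beta\epsilon^j$, with $|j|\le(n-1)/2$. The determinant of $\mathcal V\otimes\beta^{-1}$ therefore takes values $\pm1$. Twisting by it, we get a local system $\mathcal W$ with trivial determinant. Poincaré duality gives $\mathcal W^c\cong\mathcal W^\vee$ up to a character of $G_K$, and comparison at $\infty$ shows that this character is trivial. The form is symmetric because $n$ is odd. It can be scaled to be unimodular, because the reduction is absolutely irreducible. So $\mathcal W$ extends to
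$$\rho_{\mathcal W}:\pi_1(\mathcal T_{K^+})\to SL_n(W)\rtimes\{1,\theta\}.$$

**Proposition 5.1.** *For every $m\ge1$ there is a CM extension $K'/K$ such that:*

*a) $(\rho,\epsilon)$ has the same image on $G_{K'^+}$ as on $G_{K^+}$;*

*b) for $v\mid p$, we have $\rho(G_{K'_v})\equiv1\bmod p^m$, $\ \mu_{p^{m+1}}\subset K'_v$, and $[K'_v:\mathbb Q_p]>n^2$;*

*c) there is a cuspidal representation over $K'$ as in (D) whose polarized representation $\rho_1$ is congruent to $\rho$ modulo $p^m$.*

*Proof.* Let $\pi_1(\mathcal T_{K^+})$ act on the set $SL_n(W/p^m)$ by $h\mapsto\rho_{\mathcal W}(\gamma)h\rho(\gamma)^{-1}$. This defines a geometrically connected étale cover; let $\mathcal C$ be its smooth compactification. A point above $t\in\mathcal T$ gives a congruence between $\rho$ and a conjugate of $\mathcal W_t$. Every real $t\in\mathcal T$ lifts to a real point. Indeed, for odd $p$ and $n$, unimodular symmetric matrices over $W/p^m$ with the same determinant are $SL_n$-equivalent.

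The image of $(\rho,\epsilon)$ is a compact $p$-adic Lie group, so its Frattini quotient is finite. Choose finitely many large auxiliary places whose Frobenius elements meet all conjugacy classes of this quotient. Any Galois extension split at these places satisfies a).

For each place $v$ of $K^+$ we define a set $\mathcal E_v$ of $v$-adic points of $\mathcal C$:

- for $v$ real, the real points with $|t|\le\frac12$;
- for $v$ auxiliary, the $K_v^+$-points with $|t|_v\le1$, which exist by the Weil bounds;
- for $v\mid N$, the points with $|t|_v\le\delta$, where $\delta$ is small;
- for $v\mid p$, the points with $|t|_v=R$, where $R$ is large;
- for all other $v$, the points with $|t|_v\le1$.

Rumely's Fekete–Szegő theorem with local rationality conditions [Rum, Theorem 0.3] applies to sets of these types. It says that, if their Cantor capacity relative to the poles of $t$ exceeds $1$, then infinitely many algebraic points have all their conjugates in $\mathcal E_v$ for every $v$. The capacity exceeds $1$ when the global Green's matrix is negative definite. For large $R$, the region $|t|_v>R$ at $v\mid p$ is a disjoint union of discs around the poles. The local Green's matrix there is diagonal, with entries tending to $-\infty$ as $R\to\infty$. The other local matrices do not depend on $R$, so the condition holds.

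We obtain a totally real $t\in\mathcal T$ which gives the congruence over a field satisfying a).

At $v\nmid pN$, Abhyankar's lemma shows that inertia acts on $\mathcal W_t$ through a finite group, since $t$ is integral. At $v\mid N$, take $\delta$ so small that $\mathcal W/p$ is geometrically constant on the disc $|t|\le\delta$. Over a complete algebraically closed field of residue characteristic different from $p$, a closed disc has no connected $\mathbb Z/p$-cover, by Kummer theory. So $\mathcal W$ is geometrically constant there. Its fiber at $0$ comes from the Fermat hypersurface and is a sum of characters. Thus inertia again has finite image. A further totally real extension, split at the auxiliary places, makes $\mathcal W_t$ unramified outside $p$ and gives b).

Now $\mathcal V_t$ belongs to a regular polarized compatible system, which is totally odd since $n$ is odd. For $\lambda\nmid p$, the monodromy of the $\lambda$-adic member at $v\mid p$ is regular unipotent, because $|t|_v>1$. This member is irreducible: a proper subrepresentation would be a step of the monodromy filtration, and its determinant would be a Hecke character with the wrong weight at $v$.

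By [BLGGT, Theorem 5.4.1], such a compatible system becomes automorphic over a CM extension linearly disjoint from any given finite extension. So we can keep a). The character $\beta$ is Hodge–Tate, hence algebraic, because the mean of $n$ consecutive integers is an integer. Thus $\mathcal W_t$ corresponds to a conjugate self-dual cuspidal representation of weight zero. By local-global compatibility [Ca], it is unramified outside $p$ and a twist of Steinberg at all $v\mid p$. It is therefore ordinary [BLGGT, §2.1]. ∎

## §6. The lifting theorem.

The point of this section is that the precision $m$ can be fixed before the field $K'$ is chosen.

Let $\Pi$ be the image of $(\rho,\epsilon)$, and let $\mathfrak g=M_n(O)$ with the adjoint action. Choose $h_1,\dots,h_{n^2}\in\rho(G_{K(\mu_{p^\infty})})$ which span $M_n(E)$, each with distinct eigenvalues in $O$. The Lie algebra of $\Pi$ is reductive. It acts semisimply on $\mathfrak g(1)\otimes E$, without invariants. So the groups $H^i(\Pi,\mathfrak g(1)\otimes E/O)$ are finite.

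Fix $C\ge1$ such that $p^C$ is divisible by the discriminants of the $h_j$ and kills
$$\mathfrak g\Big/\sum Oh_j,\qquad\big(\mathfrak g/(\operatorname{Ad}h_j-1)\mathfrak g\big)_{tor},\qquad H^i(\Pi,\mathfrak g(1)\otimes E/O)\quad(i=0,1).$$
Put $m=12C+3$. Take $K'$ and $\rho_1$ from Proposition 5.1, and **write $K$ for $K'$** from now on. By 5.1 a), the constant $C$ keeps its properties. Let $\rho_2\equiv\rho\bmod p^m$ be an ordinary datum. We must show that $\rho_2$ is pro-automorphic. Enlarging $E$, we assume that $\rho$, $\rho_1$, $\rho_2$ and their flags are defined over $O$.

### §6.1 Auxiliary places.

Let $\mathcal S$ be the set of $\sigma\in G_{K,S}$ with $\epsilon(\sigma)=1$ and $\rho(\sigma)\in\{h_j\}$.

**Lemma 6.1.1.** *There are $\sigma_1,\dots,\sigma_s\in\mathcal S$ such that, for all $k$, any class in $H^1(G_{K^+,S},\mathfrak g(1)/p^k)$ which is trivial on each $\overline{\langle\sigma_i\rangle}$ is killed by $p^{3C}$.*

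*Proof.* Let $\xi$ be a cocycle with values in $\mathfrak g(1)\otimes E/O$ whose class is trivial on every $\sigma\in\mathcal S$. The set $\mathcal S$ is stable under multiplication by $\tau\in\ker(\rho,\epsilon)$. So $\xi(\tau)$ lies in the image of $\operatorname{Ad}h_j-1$, and $\operatorname{tr}(h_j\xi(\tau))=0$, for all $j$. Thus $p^C\xi$ is inflated from $\Pi$, and $p^{2C}\xi$ is a coboundary.

Since $H^1$ is Artinian, finitely many $\sigma$ suffice. The passage to finite coefficients costs another factor $p^C$. ∎

Choose sets $Q_\nu=\{q_1,\dots,q_s\}$ of split places, with norms $1$ modulo $p^\nu$, whose Frobenius elements tend to the $\sigma_i$. Fix a non-principal ultrafilter on the indices; "most $\nu$" refers to it. Let $\Gamma$ be the ultraproduct of the groups $G_{K^+,S\cup Q_\nu}$.

Let $Z_k$ be the ultraproduct of the groups of $1$-cocycles of $C_c(S\cup Q_\nu,\mathfrak g/p^k)$. It is finite. Its elements are tuples $(\xi,(a_v)_{v\in S})$, where $\xi$ is a cocycle on $\Gamma$ and $\xi(\gamma)=a_v-\gamma a_v$ on $G_v$.

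**Lemma 6.1.2.** *There are $O$-linear forms $x_1,\dots,x_b$ in the entries of the $a_v$ and of finitely many $\xi(\gamma)$, with*
$$b\le n^2+ns-gn(n-1)/2,$$
*whose common kernel on every $Z_k$ is killed by $p^{4C}$.*

*Proof.* Fix $k$ and take $\nu$ large. By Poitou–Tate duality, the kernel of
$$H^2_c(S\cup Q_\nu,\mathfrak g/p^k)\to\bigoplus_{q\in Q_\nu}H^2(G_q,\mathfrak g/p^k)\tag{6.1.1}$$
is dual to the group of classes in Lemma 6.1.1. So it is killed by $p^{3C}$, and its length is bounded independently of $k$.

The cohomology of $G_q$ is that of $\mathbb Z^2$ acting through $1$ and some $\operatorname{Ad}h_j$. Hence $p^C$ times any class in $H^1(G_q,\mathfrak g/p^k)$ lifts modulo any given higher power of $p$, for large $\nu$. So the obstruction to lifting an element of $p^CZ_k$ lies in the kernel of a map (6.1.1). Therefore $p^{4C}Z_k$ lies in the divisible part of $Z_\infty=\varinjlim Z_k$.

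We have $Z_k=Z_\infty[p^k]$. Thus the Pontryagin dual $L$ of $Z_\infty$ is finitely generated, with torsion killed by $p^{4C}$. It is generated by the matrix entries. Take the $x_i$ to be a basis of $L$ modulo torsion.

For the rank, measure lengths in units of the length of $O/p$. The complex has Euler characteristic $k\big(gn^2-gn(n+1)/2\big)$, and $H^0_c=0$. The target of (6.1.1) has length $nsk+O(1)$. The coboundaries have length $n^2k$. So $Z_k$ has length at most $\big(n^2+ns-gn(n-1)/2\big)k+O(1)$. ∎

### §6.2 The patched ring.

Let $P_\nu$ be the universal ring for determinants and characters satisfying the relations in (B) for $Q=Q_\nu$, and lifting those of $\rho$. At $q$ we fix an ordering of the eigenvalues of $h_j$. It is an algebra over $S_\nu=\Lambda[\Delta]$. It acts on the corresponding local factor $M_\nu$ of $M_{Q_\nu}$.

The number of generators of $P_\nu$ is bounded, because the relevant quotients of the Galois groups have a bounded number of generators (see [NT, §2]). So there is a complete Noetherian local ring $P$ with $P/\mathfrak m^k=P_\nu/\mathfrak m^k$ for each $k$ and most $\nu$. It is an algebra over $S_\infty=\Lambda[[\mathbb Z_p^{ns}]]$. By Hensel's lemma at $Q_\nu$, the data $\rho,\rho_1,\rho_2$ define $O$-points of $P_\nu$ and of $P$. Let $\mathfrak p\subset P$, $\mathfrak p_\nu\subset P_\nu$ and $\mathfrak a\subset S_\infty$ be the prime ideals of $\rho_1$.

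Over the absolutely irreducible locus of the generic fiber of $P$, consider homomorphisms $\Gamma\to\mathcal G_n$ inducing the universal determinant. They form a smooth space of relative dimension $n^2$. Indeed, the representations of the subgroup of index two form a $PGL_n$-torsor [Ch], and the form is unique up to a scalar and symmetric.

The entries of such a homomorphism are fixed linear combinations of traces. So, if it is integral, then modulo each power of $p$ it is an ultraproduct of continuous homomorphisms. We use this without further comment.

**Lemma 6.2.1.** *a) $P_{\mathfrak p}$ is regular of dimension $ng+ns$.*

*b) There is an ideal $\mathfrak j\not\subset\mathfrak p$ of $P$ such that, for each $k$ and most $\nu$, the module $(\mathfrak j+\mathfrak m^k)/\mathfrak m^k$ is a quotient of $M_\nu$.*

*Proof.* We first show that $\mathfrak p/(\mathfrak p^2+\mathfrak aP)$ is finite. A tangent vector on which $S_\infty$ is constant gives, after scaling, an integral first-order deformation of $\rho_1$ on $\Gamma$. At the auxiliary places, inertia commutes with a Frobenius element having distinct eigenvalues. So the deformation is there the sum of the characters $\chi_{q,i}$, and is unramified. It therefore comes from $G_{K^+,S}$.

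By Lemma 2.1 it is triangular at $p$, with constant and strictly increasing weights. So it is de Rham, and its class lies in $H^1_g(K^+,\operatorname{ad}\rho_1)$. By purity [Ca] this group equals $H^1_f$. Newton and Thorne [NT, Theorem A] show that $H^1_f(K^+,\operatorname{ad}\rho_1)=0$ whenever $\rho_1(G_{K(\mu_{p^\infty})})$ is enormous. That holds here, since its elements with distinct eigenvalues span $M_n(E)$. So the tangent vector is zero.

It follows that $\mathfrak p_\nu/(\mathfrak p_\nu^2+\mathfrak aP_\nu)$ has a fixed finite length for most $\nu$. Write $P_\nu=S_\nu[[X_1,\dots,X_a]]/I$, with $X_i\in\mathfrak p_\nu$. There are $f_1,\dots,f_a\in I$ whose Jacobian determinant has, at $\rho_1$, a non-zero value $J_\nu$ of fixed valuation. Write
$$f_i(X)-f_i(X')=\sum_ja_{ij}(X,X')(X_j-X_j'),\qquad\mathbf e=\det(a_{ij})\in P_\nu\widehat\otimes_{S_\nu}P_\nu.$$
Then $(z\otimes1)\mathbf e=(1\otimes z)\mathbf e$ for all $z\in P_\nu$. Also $e_\nu=\det(a_{ij}(X,0))\in P_\nu$ satisfies $e_\nu\mathfrak p_\nu\subset\mathfrak aP_\nu$ and $e_\nu(\rho_1)=J_\nu$.

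The eigenform belonging to $\rho_1$ gives a surjection $M_\nu\to O$ on which $P_\nu$ acts through $\rho_1$. By (A) we can lift it to an $S_\nu$-linear map $\lambda:M_\nu\to S_\nu$. Choose $\mu_0\in M_\nu$ mapping to $1\in O$.

For $\mu\in M_\nu$, apply the map $z\otimes z'\mapsto z\lambda(z'\mu)$ to $\mathbf e$. This defines a $P_\nu$-linear map $M_\nu\to P_\nu$, and the image of $\mu_0$ has value $J_\nu$ at $\rho_1$. The images of these maps are ideals, and their limit $\mathfrak j$ satisfies b).

For a), we know that $(S_\infty/\mathfrak a^k)_{\mathfrak a}\to(P/\mathfrak p^k)_{\mathfrak p}$ is onto, and it suffices to show that it is injective. Suppose that $f\in S_\infty$ and $zf\in\mathfrak p^k$, with $z\notin\mathfrak p$. For each $j$ and most $\nu$ we have $z_\nu f\in(p^j,\mathfrak p_\nu^k)$, where $z_\nu$ approximates $z$. Hence
$$f\cdot\lambda(e_\nu^kz_\nu\mu_0)\in(p^j,\mathfrak a^k)S_\nu.$$
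The second factor has, modulo $\mathfrak a$, a finite valuation independent of large $j$. By compactness, $fu\in\mathfrak a^k$ for some $u\notin\mathfrak a$. ∎

### §6.3 The places above $p$.

Fix $v\in S$ and put $f=[K_v:\mathbb Q_p]+2$. By Demushkin's theorem [NSW, VII.5], the maximal pro-$p$ quotient of $G_v$ has generators $\tau_1,\dots,\tau_f$ with the single relation
$$\tau_1^{p^a}[\tau_1,\tau_2]\cdots[\tau_{f-1},\tau_f]=1.$$
Here $a>m$ by 5.1 b).

Consider representations of $G_v$ which are trivial modulo $p^m$, together with the characters of a stable flag. Their values on the $\tau_i$ form a subset $\mathcal B_v$ of a closed polydisc of radius $|p^m|$.

**Lemma 6.3.1.** *$\mathcal B_v$ is a geometrically irreducible closed analytic subset, of dimension at most $n^2+[K_v:\mathbb Q_p]\,n(n+1)/2$.*

*Proof.* Let $\mathfrak b\supset\mathfrak u$ be the upper triangular and the strictly upper triangular matrices. Retaining the flag gives a space proper over the polydisc. It is a locally trivial bundle over the flag variety. So it suffices to show that the fiber is geometrically irreducible of dimension $(f-1)\dim\mathfrak b$.

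A point of the fiber sends $\tau_i$ to $1+p^mA_i$, with $A_i\in\mathfrak b$ integral. The relation forces $A_1\in\mathfrak u$. After division by $p^{2m}$, it becomes a system of $\dim\mathfrak u$ integral equations, whose reduction is
$$[A_1,A_2]+\dots+[A_{f-1},A_f]=0.$$
Consider the open set on which each positive root is non-zero on the diagonal of some $A_i$ with $i\ge3$. There we can solve the reduced equations in order of height. This gives an iterated affine bundle, smooth and geometrically irreducible of the stated dimension.

The complement of the open set has codimension at least $f-2>\dim\mathfrak u$, so it contains no component. The reduction is therefore a geometrically integral complete intersection. Hence the formal scheme is flat, and its generic fiber is geometrically integral of the same dimension. ∎

### §6.4 End of the proof.

**Proposition 6.4.1.** *The points $\rho_1$ and $\rho_2$ lie on the same irreducible component of Spec $P$.*

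*Proof.* Consider triples consisting of a point of the generic fiber of $P$, a homomorphism $\rho':\Gamma\to\mathcal G_n$ inducing its determinant, and matrices $\alpha_v\in GL_n$ for $v\in S$. To such a triple $z$ attach the vector $\Phi(z)$ made up of
$$\alpha_v^{-1}\rho'(\tau_j)\alpha_v-1,\qquad\chi_{v,i}(\tau_j)-1,\qquad x_i\big(\rho'\rho^{-1}-1,(\alpha_v-1)\big).$$

As *coordinates* of $z$ we take the following finite list:

- the entries of the $\alpha_v$;
- the values $\chi_{v,i}(\tau_j)$;
- the values of the $\chi_{q,i}$ on two Frobenius lifts which differ by a tame generator;
- the entries of $\rho'(\gamma)$, for $\gamma$ in a finite set.

We choose the finite set to contain $c$, elements $\gamma_j$ with $\rho(\gamma_j)=h_j$, all elements occurring in $\Phi$, and enough others that $P$ is topologically generated by polynomials in the coordinates.

Let $\mathcal X$ be the space of triples for which $|\Phi(z)|\le|p^m|$ and all coordinates are congruent modulo $p^{6C+1}$ to those of $(\rho,\alpha_v=1)$. It is an affinoid subdomain of the smooth space of triples over the irreducible locus. It contains $\rho$, $\rho_1$ and $\rho_2$, with $\alpha_v=1$. On $\mathcal X$ all traces agree with those of $\rho$ modulo $p^{6C+1}$. Pairing with the $\rho'(\gamma_j)$, we find that $\rho'\equiv\rho\bmod p^{5C+1}$ on all of $\Gamma$.

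We claim that, for $z,z'\in\mathcal X(\bar{\mathbb Q}_p)$, every coordinate $X$ satisfies
$$|X(z)-X(z')|\le|p|^{-5C-1}\,|\Phi(z)-\Phi(z')|.\tag{6.4.1}$$
Let $\pi$ generate the ideal of all differences between the two homomorphisms and between the two sets of matrices $\alpha_v$. If $\pi\neq0$, write the quotients of the second by the first as $1+\pi\xi$ and $1+\pi a_v$. Then $\xi$ is a cocycle for $\rho$ modulo $p^{5C+1}$, and some entry of $(\xi,(a_v))$ is a unit.

Suppose that $|\Phi(z)-\Phi(z')|\le|\pi p^{4C+1}|$. Then $(\xi,(a_v))$ defines an element of $Z_{4C+1}$, after extension of scalars, on which all the $x_i$ vanish. It is not killed by $p^{4C}$, which contradicts Lemma 6.1.2. Hence $|\pi|\le|p|^{-4C-1}|\Phi(z)-\Phi(z')|$. The values of the $\chi_{q,i}$ are simple eigenvalues of matrices close to the $h_j$, so they cost at most another factor $|p|^{-C}$. This proves the claim.

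By (6.4.1), $\Phi$ is injective. Taking $z'=\rho$, we also see that the coordinates are in fact congruent to those of $\rho$ modulo $p^{7C+2}$. So the affinoid algebra of $\mathcal X$ is topologically generated, over that of the polydisc $|\Phi|\le|p^m|$, by topologically nilpotent elements. Therefore $\Phi$ is finite [BGR, §6.3].

Let $\mathcal Y$ be the irreducible component of $\mathcal X$ through $\rho_1$. By Lemma 6.2.1 a),
$$\dim\mathcal Y=ng+ns+n^2+n^2|S|.$$
The characters $\chi_{v,i}$ are distinct at $\rho_1$, hence on a dense open subset of $\mathcal Y$. By Lemma 2.1, whose proof applies to $\Gamma$ as well, $\Phi$ maps $\mathcal Y$ into the product of the $\mathcal B_v$ and a polydisc of dimension $b$. By Lemmas 6.1.2 and 6.3.1, this product is irreducible of dimension at most
$$n^2|S|+gn(n+1)/2+n^2+ns-gn(n-1)/2=\dim\mathcal Y.$$
So the finite map $\Phi$ takes $\mathcal Y$ onto it. The product contains $\Phi(\rho_2)$, and $\Phi$ is injective. Hence $\rho_2\in\mathcal Y$. ∎

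*Proof of Theorem 2.2.* By Lemma 6.2.1 and Proposition 6.4.1, $\rho_2$ lies in the support of $\mathfrak j$. So there is a non-zero map $\mathfrak j\to O$ on which $P$ acts through $\rho_2$. By the Artin–Rees lemma, its reduction modulo $p^j$ factors through $(\mathfrak j+\mathfrak m^k)/\mathfrak m^k$ for some $k$.

Thus, for most $\nu$, there is a $\rho_2$-equivariant map $M_\nu\to O/p^j$ whose image has index bounded independently of $j$. It factors through $M_{Q_\nu,0}$, since $\rho_2$ is unramified at $Q_\nu$.

Modulo $p^\nu$, the Iwahori–Hecke algebra at $q$ is the group algebra of $\mathbb Z^n\rtimes S_n$. The generators $X_i$ of $\mathbb Z^n$ act as $\chi_{q,i}(\mathrm{Frob}_q)$. The element $e=\sum_{\sigma\in S_n}\sigma$ factors through hyperspecial level at $q$. Write $\prod_{i<i'}(X_i-X'_{i'})=\sum_la_l(X)b_l(X')$. This polynomial vanishes when $X'$ is a non-trivial permutation of $X$, so
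$$\sum_la_l\,e\,b_l=\prod_{i<i'}(X_i-X_{i'}).$$
The right side has bounded valuation at $\rho_2$. So the composite $M\to M_{Q_\nu,0}\to O/p^j$ still has image of bounded index.

By the Chebotarev theorem, the operators away from $Q_\nu$ generate the Hecke algebra. Letting $j\to\infty$, we conclude that $\rho_2$ lies in the support of $M$. It is therefore pro-automorphic. ∎

## §7. The case of regular schemes.

We prove Theorem 0.3. The Hodge–Tate weights of $V^j$ lie between $0$ and $\min(j,d-1)$. So those of $V^j(r)$ are at most $-2$ if $r\ge j+2$ or $r>d$.

Restrict to a CM field over which $V^j$ is an extension of characters. Theorem 0.1 and corestriction give $H^2(G_{\mathbb Q,\Sigma},V^j(r))=0$ for large $\Sigma$. By Poitou–Tate duality, the dual $V^j(r)^*(1)$ then has no everywhere locally trivial classes and no local invariants at the places of $\Sigma$. So the vanishing also holds for smaller $\Sigma$. This proves a).

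Let $r>d$. The Euler characteristic formula gives
$$\dim H^1(G_{\mathbb Q,\Sigma},V^j(r))=\dim V^j(r)^{c=-1}=\dim H^j(X(\mathbb C),\mathbb R(r-1))^+.$$
The last space is the Deligne cohomology group, since $F^r=0$. As $H^0$ and $H^2$ vanish, the Leray spectral sequence identifies the first space with $H^{j+1}(X[1/\Sigma],\mathbb Q_p(r))$.

Let $\ell\ne p$. By absolute purity, the cohomology of $\mathbb Q_p(r)$ with supports in $X_{\mathbb F_\ell}$ is dual to $H^*(X_{\mathbb F_\ell},\mathbb Q_p(d-r))$. This vanishes, because $d-r<0$ and the Frobenius eigenvalues on the geometric cohomology are algebraic integers. So we may replace $X[1/\Sigma]$ by $X[1/p]$. This gives the first formula of b).

For the same reason, no Euler factor has a zero or a pole at $s=d-r$. By Brauer induction, $L(V^j,s)$ is a quotient of products of Hecke $L$-functions. Their functional equations and $\Gamma$-factors show that its order at $d-r$ is $\dim V^j(d-r)^{c=1}$. By Poincaré duality this equals $\dim V^{2d-2-j}(r)^{c=-1}$. The alternating sum gives the second formula of b).

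Finally, for $r>d$, Artin–Verdier duality identifies $H^j_{et}(X,\mathbb Z/p^k(r))$ with $H^j(X[1/p],\mu_{p^k}^{\otimes r})$; see [FM, §6]. Under the hypothesis of c), the rank of $H^{j+1}_{et}(X,\mathbb Z(r))$ is therefore the dimension computed in b). ∎

## Appendix: The monodromy group.

We keep the notation of §5, and let $k$ be the residue field of $W=\mathbb Z_p[\zeta_N]$.

**Proposition A.1.** *The geometric monodromy group of $\mathcal V$, acting on a stable lattice, contains $SL_n(W)$.*

*Proof.* By Levelt's theorem [BH, §3], the hypergeometric group is generated by the companion matrices $u$ of $(X-1)^n$ and $h$ of $\prod_{b\in\mathcal B}(X-\zeta_N^b)$. Let $H\subset GL_n(k)$ be its reduction. The element $u^{-1}h$ is a reflection.

The group $H$ is absolutely irreducible. Otherwise the reflection would act trivially on a non-zero submodule or quotient, and $u$ and $h$ would share an eigenvalue. Also $H$ is generated by the conjugates of the reflection, since $u$ and $h$ have coprime orders.

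We use the classification of Wagner [Wag] and Zalesskii–Serezhkin [ZS]. In odd characteristic and dimension $n\ge9$, a finite irreducible group generated by reflections is monomial, or preserves a non-degenerate symmetric form, or is conjugate to a group between $SU_n(q)$ and $GU_n(q)$, or between $SL_n(q)$ and $GL_n(q)$.

Suppose that $H$ is monomial. The single Jordan block $u$ permutes the lines cyclically. So $h$ has at most two cycles, one of length between $n/2$ and $n$. This length divides $N$, which is impossible.

The stabilizer of $\mathcal B$ in $(\mathbb Z/N)^\times$ is trivial, since $1$ is its only odd element. A symmetric form would give $-\mathcal B=\mathcal B$. The unitary case would give $q\equiv-1\bmod N$, which is excluded by the choice of $\ell_1$. In the linear case $q\equiv1\bmod N$, so $k\subset\mathbb F_q$, and a comparison of orders gives $H\supset SL_n(k)$.

Pulling back by $t\mapsto t^N$ replaces $H$ by a normal subgroup with cyclic quotient, and this still contains $SL_n(k)$. Finally, for $n\ge9$ and $|k|\ge4$, a closed subgroup of $GL_n(W)$ whose reduction contains $SL_n(k)$ contains $SL_n(W)$ [Ma]. ∎

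## References

[BGR] Bosch, S., Güntzer, U. and Remmert, R. Non-Archimedean Analysis. Springer (1984).

[BH] Beukers, F. and Heckman, G. Monodromy for the hypergeometric function ${}_nF_{n-1}$. Invent. Math. 95 (1989).

[BLGGT] Barnet-Lamb, T., Gee, T., Geraghty, D. and Taylor, R. Potential automorphy and change of weight. Ann. of Math. 179 (2014).

[Ca] Caraiani, A. Local-global compatibility and the action of monodromy on nearby cycles. Duke Math. J. 161 (2012); Monodromy and local-global compatibility for $l=p$. Algebra Number Theory 8 (2014).

[Ch] Chenevier, G. The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings. In Automorphic Forms and Galois Representations, vol. 1, Cambridge (2014).

[DT] Dotto, A. and Thorne, J. On the modularity of residually reducible Galois representations of rank 2. arXiv:2610.41764.

[FM] Flach, M. and Morin, B. Weil-étale cohomology and zeta-values of proper regular arithmetic schemes. Doc. Math. 23 (2018).

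[Ge] Geraghty, D. Modularity lifting theorems for ordinary Galois representations. Math. Ann. 373 (2019).

[HST] Harris, M., Shepherd-Barron, N. and Taylor, R. A family of Calabi–Yau varieties and potential automorphy. Ann. of Math. 171 (2010).

[Ja] Jannsen, U. On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology. In Galois Groups over $\mathbb Q$, MSRI Publ. 16 (1989).

[Kat] Kato, K. $p$-adic Hodge theory and values of zeta functions of modular forms. Astérisque 295 (2004).

[Ki] Kings, G. The Tamagawa number conjecture for CM elliptic curves. Invent. Math. 143 (2001).

[Kz] Katz, N. Another look at the Dwork family. In Algebra, Arithmetic, and Geometry, vol. II, Progr. Math. 270 (2009).

[La] Labesse, J.-P. Changement de base CM et séries discrètes. In On the Stabilization of the Trace Formula, International Press (2011).

[Li] Lichtenbaum, S. Special values of zeta-functions of regular schemes. arXiv preprint (2017).

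[Ma] Manoharmayum, J. A structure theorem for subgroups of $GL_n$ over complete local Noetherian rings with large residual image. Proc. Amer. Math. Soc. 143 (2015).

[MR] Mazur, B. and Rubin, K. Diophantine stability. Amer. J. Math. 140 (2018).

[MW] Mœglin, C. and Waldspurger, J.-L. Le spectre résiduel de $GL(n)$. Ann. Sci. École Norm. Sup. 22 (1989).

[NSW] Neukirch, J., Schmidt, A. and Wingberg, K. Cohomology of Number Fields. Second edition, Springer (2008).

[NT] Newton, J. and Thorne, J. Adjoint Selmer groups of automorphic Galois representations of unitary type. J. Eur. Math. Soc. 25 (2023).

[Pa] Pan, L. The Fontaine–Mazur conjecture in the residually reducible case. J. Amer. Math. Soc. 35 (2022).

[Rub] Rubin, K. The "main conjectures" of Iwasawa theory for imaginary quadratic fields. Invent. Math. 103 (1991).

[Rum] Rumely, R. Capacity Theory with Local Rationality: The Strong Fekete–Szegő Theorem on Curves. Math. Surveys Monogr. 193 (2013).

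[So] Soulé, C. $K$-théorie des anneaux d'entiers de corps de nombres et cohomologie étale. Invent. Math. 55 (1979).

[SW] Skinner, C. and Wiles, A. Residually reducible representations and modular forms. Publ. Math. IHÉS 89 (1999).

[Wag] Wagner, A. Determination of the finite primitive reflection groups over an arbitrary field of characteristic not 2, I–III. Geom. Dedicata 9 (1980) and 10 (1981).

[Wal] Waldschmidt, M. A lower bound for the $p$-adic rank of the units of an algebraic number field. In Topics in Classical Number Theory, Colloq. Math. Soc. János Bolyai 34 (1984).

[ZS] Zalesskii, A. and Serezhkin, V. Finite linear groups generated by reflections. Math. USSR Izv. 17 (1981).
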